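\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\cM}{\mathcal M_\epsilon(V)}
\newcommand{\U}{\mathcal U}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\vol}{vol}

\title{Most thick hyperbolic 3-manifolds are Haken}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We choose a manifold uniformly at random among all closed orientable hyperbolic 3-manifolds of volume at most $V$ and systole at least $\epsilon$. We prove that, for every sufficiently small $\epsilon$, it is Haken with probability at least $1-V^{-V/125}$ once $V$ is large.
\end{abstract}

\maketitle

\section{Introduction}

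A closed orientable hyperbolic 3-manifold is \emph{Haken} if it contains an embedded two-sided incompressible surface. By Agol's theorem \cite{Agol}, it always has a Haken finite cover. How often the manifold is itself Haken is an old question, and the evidence has mostly suggested that this is rare. All but finitely many Dehn fillings of the figure-eight knot complement are non-Haken \cite{Thurston}. Only about 21\% of the Hodgson--Weeks census is Haken \cite{BT}. Rivin conjectured that random Heegaard splittings are non-Haken \cite[Conjecture 11.9]{Rivin}.

The question requires a probability measure, and the usual ones come from particular constructions. The models of Dunfield and Thurston \cite{DT} have bounded Heegaard genus. The random gluings of truncated tetrahedra of Petri and Raimbault \cite{PR}, whose length spectrum was determined by Roig-Sanchis \cite{RS}, have boundary. Their doubles are closed, but both papers point out that these are special because of their symmetry.

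In this article we work with the uniform measure on the manifolds themselves.

\subsection{Main result}
Let $\cM$ be the set of isometry classes of closed orientable hyperbolic 3-manifolds of volume at most $V$ whose closed geodesics all have length at least $\epsilon$. The condition on the length spectrum makes this set finite. The Hodgson--Weeks census is an approximation to such a set, with $V=6.5$.

\begin{theorem}\label{main}
There exists $\epsilon_0>0$ such that, for every $\epsilon\in(0,\epsilon_0]$ and all sufficiently large $V$,
\[
\frac{\#\{M\in\cM : M\text{ is not Haken}\}}{\#\cM}\le V^{-V/125}.
\]
\end{theorem}

The proof rests on two results, which hold for every fixed $\epsilon>0$.

\begin{theorem}\label{genus}
Let $\eta>0$. For $V$ large, every non-Haken $M\in\cM$ has Heegaard genus at most $\big(\frac1{\pi\sqrt{2\pi}}+\eta\big)V$.
\end{theorem}

\begin{theorem}\label{count}
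Let $\eta>0$. For $V$ large and all $g\le V$, at most $V^{g+\eta V}$ manifolds in $\cM$ have a strongly irreducible Heegaard splitting of genus at most $g$.
\end{theorem}

The constant $\epsilon_0$ is the systole of one explicit manifold. We do not know whether the conclusion of Theorem \ref{main}, with a smaller exponent, holds for all $\epsilon$. Nor do we know whether a typical member of $\cM$ has positive first Betti number.

\subsection{Structure and ideas of the proof}
Let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron. A variant of the doubles of \cite{PR,RS} gives about $V^{V/2v_8}$ thick manifolds. Theorem \ref{main} then follows from Theorems \ref{genus} and \ref{count}, because
\[
\frac1{\pi\sqrt{2\pi}}=0.1269\ldots<0.1364\ldots=\frac1{2v_8}.
\]

For Theorem \ref{genus}, we sweep out $M$ by the level sets of a Gaussian function. They have area at most about $V/\sqrt{2\pi}$. The Allen--Cahn flow turns this sweepout into a nested chain of minimal surfaces, whose genus is at most about their area divided by $\pi$. In a non-Haken manifold such a chain can be thinned to a single Heegaard surface.

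For Theorem \ref{count}, we describe $M$ by an evolving graph of bounded degree. A local change of the graph costs a bounded number of bits, while an edge closing a long cycle costs about $\log V$ bits. So we must cross $M$ with $O(V)$ local changes and only about $g$ such edges. To do this we cut the two handlebodies into layers along minimal surfaces. The Gauss--Bonnet formula shows that a layer is a thin slab outside a part controlled by its volume and topology. We cross that part with a discrete mean convex flow.

\subsection{Organisation}
Section \ref{model} gives the lower bound on $\#\cM$ and fixes our conventions. Section \ref{step1} proves Theorem \ref{genus}. Section \ref{step2} proves Theorem \ref{count} and deduces Theorem \ref{main}.

\subsection{Notes and references}
The order of magnitude $\#\cM=V^{\Theta(V)}$ follows from the method of Burger, Gelander, Lubotzky and Mozes \cite{BGLM}. Non-Haken manifolds can have arbitrarily large Heegaard genus \cite{AgolSmall}.

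Several ideas are borrowed. The map to a sphere in Section \ref{step1} is a version of the one of Besson, Courtois and Gallot \cite{BCG}. Random cuts were used to bound Cheeger constants of surfaces in \cite{BCP}. Thin position was combined with minimal surfaces by Lackenby \cite{Lackenby}. The decomposition into layers belongs to the programme of Pitts and Rubinstein, completed by Ketover, Liokumovich and Song \cite{KLS}, and a version of it appears in work of Colding and Gabai \cite{CoG}. Lemma \ref{code} adapts the encoding of Sleator, Tarjan and Thurston \cite{STT}.

\section{Random manifolds: The uniform model}\label{model}

\subsection{A lower bound}
The doubles in \cite{PR} have systole tending to zero. To keep the systole bounded below, we take covers of a single such double.

\begin{prop}\label{lower}
There exists $\epsilon_0>0$ such that $\#\mathcal M_{\epsilon_0}(V)\ge V^{0.136V}$ for $V$ large.
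\end{prop}

\begin{proof}
Let $p$ be a large prime. Take $2p$ copies of a truncated tetrahedron, indexed by $\mathbb Z/p\times\{\pm\}$, with hexagonal faces coloured $0,1,2,3$. Glue face $i$ of $(x,+)$ to face $i$ of $(x+i,-)$ by the identity. The interior edges of the complex correspond to the two-coloured cycles of its dual graph. There are six of these, and each visits every vertex.

Remove from the dual graph three edges of colours $0,1,2$ at mutual distance at least $3$. The resulting graph $\Gamma$ is connected and has $4p-3$ edges. The six cycles become nine arcs, each with at least four vertices. Unglue the corresponding faces and double along them. This gives an orientable manifold $N$ made of $4p$ truncated tetrahedra, with nine interior edges, each of valence at least $8$.

Let $M_0$ be the double of $N$ along its boundary. As in \cite{PR,RS}, it is a Dehn filling of a cusped manifold made of $8p$ regular ideal octahedra. This manifold has disjoint cusp sections tiled by unit squares, and the filling slopes have lengths equal to the valences. By the $2\pi$-theorem \cite{BH} and geometrisation, $M_0$ is hyperbolic, and $\vol(M_0)<8pv_8$ by \cite{Thurston}. Let $\epsilon_0$ be its systole.

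At least $(d!)^{4p-3}/d$ labellings of the edges of $\Gamma$ by permutations of $d$ letters define a connected cover of $\Gamma$. By Cauchy--Schwarz, at least $(d!)^{8p-15}/d^2$ pairs of such labellings have the same products along the nine arcs. Put the two labellings on the two halves of $N$, and the identity on the six edges between the halves. The holonomy around every interior edge is trivial, so we obtain a connected cover of $N$, and by doubling one of $M_0$. Each isomorphism class of covers arises at most $(d!)^{4p}$ times. Hence $M_0$ has at least $(d!)^{4p-15}/d^2$ non-isomorphic covers of degree $d$.

A covering map $M\to M_0$ is determined up to homotopy by the approximate images of a net of $O(d)$ points of $M$. So at most $e^{O(d)}$ of these covers are isometric to a given $M$. Taking $d=\lfloor V/8pv_8\rfloor$ gives $V^{(4p-15)V/8pv_8-o(V)}$ manifolds, which suffices for $p$ large.
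\end{proof}

\subsection{Conventions on minimal surfaces}\label{conv}
We write $|F|$ for the area of a surface, $K$ for its Gauss curvature and $\II$ for its second fundamental form. The genus of a disconnected surface is the sum of the genera of its components. A \emph{compression body} is obtained from a collar of a connected surface $\partial_+$ by adding 2- and 3-handles, or dually from a collar of $\partial_-$ by adding 0- and 1-handles.

Whenever we use minimal surfaces, we replace the metric of $M$ by a bumpy one, as close to it in $C^\infty$ as we wish \cite{White}. Closed stable minimal surfaces are then strictly stable, and only finitely many closed embedded minimal surfaces have area and index below given bounds \cite{Sharp}. Every minimal surface has $K\le-1/2$, so closed ones satisfy $|F|\le4\pi|\chi(F)|$.

We use the following facts from \cite{MSY,HS}. A compact region of $M$ with piecewise smooth, weakly mean convex boundary and convex corners is irreducible, since $M$ has no minimal spheres. An incompressible surface in such a region is isotopic, relative to its boundary, to an embedded stable minimal surface. For closed surfaces there are the usual two degenerations: parallel components may coincide, and a component may double cover a one-sided surface. We refer to this procedure as \emph{minimising} the surface.

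\section{Proof step 1: The genus of non-Haken manifolds}\label{step1}

\subsection{A Gaussian sweepout}

\begin{prop}\label{gauss}
Let $\eta>0$. For $V$ large, every $M\in\cM$ carries a Morse function whose level sets all have area at most $((2\pi)^{-1/2}+\eta)V$.
\end{prop}

\begin{proof}
Constants here depend only on $\epsilon$ and $\eta$. Let $Z\subset M$ be a maximal $\epsilon$-separated set. Its preimage $\tilde Z\subset\mathbb H^3$ is $\epsilon$-separated and $\epsilon$-dense. Fix $s>1$ close to $1$, and put
\[
\psi(t)=\max(e^{-st}-e^{-sR},0),\qquad
\varphi_z(x)=\Big(\sum_{\tilde z\text{ lifting }z}\psi(d(\tilde x,\tilde z))^2\Big)^{1/2}\quad(z\in Z).
\]
The series $\sum_{\tilde z\in\tilde Z}e^{-2sd(\tilde x,\tilde z)}$ converges uniformly in $x$ and $M$, and is bounded below. So for $R$ large,
\[
\sum_z|\nabla\varphi_z|^2\le s^2\sum_{\tilde z\in\tilde Z}e^{-2sd(\tilde x,\tilde z)}\le(1+\eta/2)\sum_z\varphi_z^2 .
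\]
Normalise the vector $(\varphi_z)$ and mollify it at a small fixed scale. Append small multiples of cut-off local coordinates, and normalise again. This gives a smooth map $\Phi$ from $M$ to the unit sphere of some $\mathbb R^n$ with Hilbert--Schmidt norm $|d\Phi|^2\le1+\eta$. Its second derivative is bounded, $d\Phi$ is uniformly injective, and each coordinate is supported in a ball of bounded radius.

Let $f=\langle\Phi,\xi\rangle$, where $\xi$ is a standard Gaussian vector. At each point, $f$ is a standard Gaussian variable, and $\nabla f$ is independent of it and uniformly non-degenerate. Hence $f$ is almost surely Morse. Since the dimension is three, $Q=2|\nabla^2f|/|\nabla f|$ has bounded second moment.

Apply the divergence theorem to $\nabla f/|\nabla f|$, whose divergence is at most $Q$ in absolute value. With the coarea formula, this gives for every interval $I$
\[
\sup_{t\in I}|f^{-1}(t)|\le\frac1{|I|}\int_{\{f\in I\}}|\nabla f|+\int_{\{f\in I\}}Q,
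\]
where the first term is omitted if $I$ is unbounded. The first term has expectation at most $\sqrt{(1+\eta)/2\pi}\,V$, and the second at most $CV\,\mathbb P[f(x)\in I]^{1/2}$. For fixed $I$ both have variance $O(V)$, because the integrands are independent beyond a bounded distance. Divide $\mathbb R$ into finitely many intervals of small Gaussian measure and apply Chebyshev's inequality.
\end{proof}

\subsection{A nested chain of minimal surfaces}

\begin{prop}\label{chain}
Suppose that $M$, with its bumpy metric, has a Morse function $f$ whose level sets have area less than $\omega$. Then there are compact regions
\[
\emptyset=A_0\subset B_1\subset A_1\subset\dots\subset B_m\subset A_m=M
\]
such that each $\partial B_i$ is minimal, of index one and of area at most $\omega$. Moreover, up to isotopy, $B_i$ is obtained from $A_{i-1}$ by adding disjoint $I$-bundles over closed surfaces and then 0- and 1-handles. In the same way $\overline{M\setminus B_i}$ is obtained from $\overline{M\setminus A_i}$.
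\end{prop}

\begin{proof}
Consider the Allen--Cahn energy
\[
E_\lambda(u)=\frac3{2\sqrt2}\int_M\Big(\frac\lambda2|\nabla u|^2+\frac{(1-u^2)^2}{4\lambda}\Big).
\]
It $\Gamma$-converges to the perimeter as $\lambda\to0$, when a region $A$ is identified with $2\cdot\mathbf 1_A-1$. We use the following theorem of Chodosh and Mantoulidis \cite{CM}, combined with the index bound of \cite{Gaspar}. Any sequence of critical points with $\lambda\to0$, energy at most $\omega$ and index at most one subconverges in $L^1$ to a region with smooth minimal boundary. The energies converge to the area of this boundary, and the critical points are eventually non-degenerate and of the same index as the boundary. In particular, for small $\lambda$ there are finitely many such critical points.

\smallskip\noindent\textit{A chain of critical points.}
Put $w=|\nabla f|_\theta:=(|\nabla f|^2+\theta^2)^{1/2}$ and
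\[
\gamma_t=\tanh\frac{t-f}{\sqrt2\lambda w},\qquad t\in[\min f-1,\max f+1].
\]
The measures $|\nabla f|^{-1}dA$ on the level sets are finite and vary continuously with $t$. By the coarea formula,
\[
\limsup_{\lambda\to0}\ \sup_tE_\lambda(\gamma_t)\le\sup_t\int_{f^{-1}(t)}\frac w{|\nabla f|}.
\]
So for small $\theta$ and $\lambda$, the path $\gamma_t$ is strictly increasing and has energy less than $\omega$.

Every orbit of the gradient flow of $E_\lambda$ converges \cite{Simon}. The initial data whose limit has index at least two lie in countably many $C^1$ submanifolds of codimension at least two. These are the preimages of local centre-stable manifolds under the flow, whose derivative has dense range \cite{Henry}. After adding one small generic function to all the $\gamma_t$, we may therefore assume that each $\gamma_t$ flows to a critical point $L(t)$ of index at most one.

By the comparison principle, $L$ is a non-decreasing step function from $-1$ to $1$. Its stable values are taken on open sets. An unstable value is taken only once, since the positive difference of two ordered orbits converging to it would grow. So the values of $L$ form a chain
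\[
-1=u_0<v_1<u_1<\dots<v_m<u_m=1,
\]
with $u_i$ stable and $v_i$ of index one. Moreover,
\begin{equation}\label{largest}
\text{every critical point $u\le v_i$ other than $v_i$ satisfies $u\le u_{i-1}$.}
\end{equation}
Indeed, $u<v_i$ everywhere. If $L(t)=v_i$, the orbit of $\gamma_t$ eventually lies strictly above $u$, and then so do the orbits of nearby $\gamma_{t'}$.

Let $\lambda\to0$. There are finitely many possible limit regions, and consecutive terms of the chain have different indices, so $m$ stays bounded. Along a subsequence, $u_i\to A_i$ and $v_i\to B_i$.

\smallskip\noindent\textit{The topology of a step.}
Let $T$ be the unstable component of $\partial B_i$. By the maximum principle it is disjoint from $A_{i-1}$. Compress $T$ as much as possible in $\overline{B_i\setminus A_{i-1}}$ and minimise the result. We obtain stable surfaces which bound a compression body together with $T$. Remove this compression body from $B_i$, and let $A'\supset A_{i-1}$ be the closure of the interior of what remains. Then $B_i$ is obtained from $A'$ as in the statement, the $I$-bundles being the parts that have collapsed onto surfaces. It remains to show that $A'\subset A_{i-1}$.

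Since $\partial A'$ is strictly stable, $A'$ is a strict local minimiser of the perimeter in $L^1$ \cite{IM}. Choose $u'\to A'$ with $E_\lambda(u')\to|\partial A'|$. As $\max(u',v_i)\to B_i$, $\Gamma$-convergence gives
\[
E_\lambda(\min(u',v_i))=E_\lambda(u')+E_\lambda(v_i)-E_\lambda(\max(u',v_i))\le|\partial A'|+o(1).
\]
As in \cite{KS}, for small $\lambda$ the orbit of $\min(u',v_i)$ therefore cannot leave a given small $L^1$-ball around $A'$. It stays below $v_i$, so its limit lies below $u_{i-1}$ by \eqref{largest}. Hence $A'\subset A_{i-1}$. The statement for the complements is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{genus}}
Apply Proposition \ref{chain} to the function of Proposition \ref{gauss}. On a minimal surface in a hyperbolic manifold, $|\II|^2+\mathrm{Ric}(\nu,\nu)=-2K-4$. We may use this identity for the bumpy metric, at the price of an arbitrarily small error.

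The integral of this quantity over a component $F$ of genus $h\ge2$ is $8\pi(h-1)-4|F|$. If $F$ is stable the integral is non-positive, so $h\le2(h-1)\le|F|/\pi$. If $F$ has index one, the integral is at most $4\pi(h+3)$ by the Hersch--Yang--Yau argument (see \cite[Appendix A]{MN}), so $h\le|F|/\pi+5$. Thus each $\partial B_i$ has genus at most $\omega/\pi+6$.

An $I$-bundle over a closed surface can be built from handles without exceeding the genus of its boundary by more than one, and 1-handles never decrease genus. So $M$ has a handle decomposition all of whose levels have genus at most $\omega/\pi+7$.

Scharlemann and Thompson \cite{ST} give a level the complexity $\sum(2h-1)$, summed over its non-spherical components. A thin decomposition minimises, in particular, the largest complexity, and they prove that its thin levels are incompressible. As $M$ is irreducible and non-Haken, a thin decomposition is a Heegaard splitting. Its genus is at most $\omega/\pi+7$, where $\omega=((2\pi)^{-1/2}+o(1))V$. \qed

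\section{Proof step 2: Counting manifolds of given genus}\label{step2}

In this section, $c$, $C$, the symbol $\lesssim$ and the word ``bounded'' refer to constants that depend only on $\epsilon$.

\subsection{Encoding manifolds by graphs}
We start from the empty graph and allow five \emph{moves}:
\begin{itemize}
\item create an isolated vertex;
\item \emph{join} any two vertices by a new edge;
\item \emph{shortcut}: given two edges at a vertex, add an edge between their other ends;
\item delete an edge;
\item mark an edge.
\end{itemize}
Multiple edges are allowed. Let $J$ be the graph formed by all the joins made so far, deleted or not. The \emph{outcome} is the graph formed by all the marked edges, deleted or not. The ends of a path of length $\ell$ can be connected by $O(\ell)$ shortcuts and deletions, with no join.

\begin{lemma}\label{code}
Consider the sequences of at most $n$ moves during which all degrees stay at most $D$, and for which $b_1(J)\le k$. They have at most $C(D)^nn^k$ outcomes up to isomorphism.
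\end{lemma}

\begin{proof}
Give each new edge-end a label in $\{1,\dots,D\}$ not currently used at its vertex. Let every vertex keep a chronological log of the moves involving it, recording its role and the labels concerned. The logs have total length $O(n)$.

The logs order the edges of $J$ at each vertex. With these orders, $J$ is described by a plane spanning forest with at most $2k$ extra half-edges, together with a matching of the latter. So there are at most $C(D)^nn^k$ possibilities for $J$ with its logs.

These data determine the outcome. Once both ends of an edge are known, its $i$-th use logged at one end is its $i$-th use logged at the other. By induction on time, this identifies both ends of every shortcut.
\end{proof}

\begin{lemma}\label{nerve}
Let $\U$ be a finite cover of $M\in\cM$ by compact connected sets of diameter less than $\epsilon/10$. Let $G$ be a graph with vertex set $\U$ in which adjacent sets intersect. Suppose that, among the members meeting any sufficiently small connected set, one is adjacent to all the others. Then the flag complex of $G$ has fundamental group $\pi_1(M)$.
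\end{lemma}

\begin{proof}
Call the flag complex $\Delta$. Choosing a point in each member and extending by geodesic simplices gives a map $\beta:\Delta\to M$. For each simplex $\sigma$ of a fine triangulation of $M$, the members meeting $\sigma$ span a cone $\Delta_\sigma$. So there is a map $\alpha:M\to\Delta$ with $\alpha(\sigma)\subset\Delta_\sigma$. The map $\beta\alpha$ is close, hence homotopic, to the identity, so $\alpha_*$ is injective on $\pi_1$.

Each member $U$ is connected, and is a vertex of the contractible complex $\Delta_\sigma$ whenever $\sigma$ meets $U$. Hence an edge loop of $\Delta$ is homotopic to the image of a loop that runs along its members in turn. So $\alpha_*$ is surjective.
\end{proof}

By Mostow rigidity, such a graph $G$ determines $M$. We will obtain one as an outcome.

\subsection{Cutting into layers}
Let $M\in\cM$ have a strongly irreducible Heegaard splitting of genus $g\le V$. By the main theorem of \cite{KLS}, one of the following holds.
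\begin{enumerate}[label=(\Alph*)]
\item An index one minimal surface cuts $M$ into two handlebodies of genus $g$.
\item Cutting $M$ along a one-sided minimal surface gives a handlebody of genus $g-1$ with stable boundary.
\end{enumerate}
In case (B) we work in the cut-open manifold, and intersections with balls of $M$ are understood as preimages.

\begin{defi}
A \emph{layer} is a compression body $W$ with minimal boundary such that $T=\partial_+W$ has index one, $S=\partial_-W$ is stable or empty, and the interior of $W$ contains no closed embedded minimal surface. We put
\[
b(W)=b_1(W)-b_1(S),\qquad n(W)=\vol(W)+\chi(S)-\chi(T).
\]
\end{defi}

Here $b(W)$ is the genus of $T$ minus the genus of $S$. Both $b(W)$ and $b_0(S)-1$ are at most $n(W)$.

\begin{prop}\label{layers}
Each handlebody $H$ above can be cut into finitely many layers, each of which either has $T$ as its outer boundary or is a product.
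\end{prop}

\begin{proof}
Consider families of disjoint connected minimal surfaces of index at most one that contain $\partial H$ and cut $H$ into compression bodies, each with $\partial_+$ outermost. Their members have genus at most $g$, so there is a maximal family. Let $X$ be one of its pieces. Any minimal surface of index at most one that is obtained by compressing $\partial_+X$ in $X$, or that is parallel to a component of $\partial X$, could be added to the family. Hence it already lies in $\partial X$.

Suppose first that $\partial_+X$ is unstable. If the interior of $X$ contains a closed minimal surface, cut along it. Then compress $\partial_+X$ as much as possible and minimise. No degeneration occurs, since the resulting components bound disjoint handlebodies in $H$. By maximality they lie in $\partial_-X$, so the compression body that they cut off is all of $X$. Thus no cut was made, $\partial_-X$ is stable, and $X$ is a layer.

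Suppose next that a component $T$ of $\partial_-X$ is unstable. Cut in the same way and minimise the incompressible surface $T$. By maximality the result is $\partial_+X$. So no cut was made, and $X$ is a product layer.

Finally, suppose that $\partial X$ is stable. The local min-max theorem of \cite{KLS} (see \cite[Proposition 4.5]{CGK}) concerns a manifold with strictly stable boundary and a strongly irreducible splitting. It gives an interior minimal surface of index at most one, obtained from the splitting surface by surgeries. Apply it to a surface parallel to $\partial_+X$, which has no compressing discs on its outer side. All essential surgeries are inwards, because the negative boundary of a compression body is incompressible. This contradicts maximality.
\end{proof}

Over the layers of $H$, the numbers $b(W)$ add up to the genus of $H$. Over all layers, $\sum n(W)\le V+4g$.

\subsection{Geometry of a layer}
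Closed stable surfaces have bounded curvature, by Schoen's estimate \cite{Schoen}. For index one this can fail near one point only.

\begin{lemma}\label{neck}
There are absolute constants $c_0,C_0,C_1>0$ with the following property for all small $\rho$. Let $T$ have index one, and let $|\II|$ attain a maximum greater than $1/\rho$ at $p$. Then the closed intrinsic ball $N=B_T(p,C_0\rho)$ satisfies
\[
\int_N(-K)\ge c_0,\qquad |B_T(p,2C_0\rho)|\le C_1\rho^2,
\]
and $|\II|\le1/\rho$ within distance $\rho$ of $T\setminus N$.
\end{lemma}

\begin{proof}
Let $s=1/|\II|(p)$. Elliptic estimates at scale $s$ give the first inequality. By Schoen's estimate, $B_T(p,as)$ is unstable for an absolute constant $a$. Its complement is therefore stable, and the same estimate gives the last assertion.

For the area we follow Pogorelov \cite{Pogorelov}. Let $R=2C_0\rho$, $B=B_T(p,R)$ and $\phi=1-d(p,\cdot)/R$. Gauss--Bonnet, integrated twice along concentric circles, gives $|B|\le\pi R^2-\frac12R^2\int_BK\phi^2$. Now use $\phi$ in the stability inequality, cut off between the radii $as$ and $2as$. Since $|\II|\le1/s$, the cut-off contributes $O(1)$. We get $-2\int_BK\phi^2\le(R^{-2}+6)|B|+O(1)$. Together these give $|B|=O(R^2)$.
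\end{proof}

We call $N$ the \emph{neck} of $T$. If $|\II|\le1/\rho$ everywhere, there is no neck. We fix scales $\delta\ll r\ll\rho\ll\min(\epsilon,1)$ depending only on $\epsilon$, and a maximal $(r/10)$-separated set $Z\subset M$.

Let $W$ be a layer. In a ball of radius $10r$, a component of $\partial W$ that is not contained in the neck is a nearly flat disc, which we call a \emph{sheet}. Distinct sheets extend to disjoint graphs at a scale comparable to $\rho$. By Harnack's inequality and Schauder estimates, the gap $h$ between two of them has comparable values throughout the ball, and $|\nabla h|+|\nabla^2h|\lesssim h$. Of any three sheets, one separates the other two. So a connected part of $W$ in the ball meets at most two sheets.

From now on, \emph{distances in $W$ are measured in its path metric}. For the measure given by volume plus boundary area, balls of radius $r$ in $W$ have bounded mass, by the previous paragraph and Lemma \ref{neck}. Balls of radius $r/100$ have mass at least $c$, by the lower area bound for intrinsic balls of minimal surfaces. Hence a ball of radius $L$ is covered by $C(L)$ balls of radius $r/10$. We call a family of points or sets \emph{sparse} if each ball of radius $L$ meets at most $C(L)$ of them.

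A \emph{cell} at $z\in Z$ is a component of $W\cap B(z,5r)$ that meets $B(z,4r)$. Cells have bounded diameter and form a sparse family. A cell is a \emph{slab} if it misses the neck, lies between a sheet of $S$ and a sheet of $T$, and is within $\delta$ of both.

\begin{lemma}\label{slabs}
The surface $S$ minimises area in its homology class in $W$. We have $|T|-|S|\lesssim n(W)$, and the number of cells that are not slabs is $\lesssim n(W)$.
\end{lemma}

\begin{proof}
A minimiser is a closed stable minimal surface in $W$, so it is $S$. Consequently, away from the neck, two sheets of $S$ cannot face each other across $W$ at distance less than $\delta$. Otherwise we could replace two discs by a thin annulus and decrease the area.

Let $P$ be the set of $x\in S$ such that the component of $W\cap B(x,5r)$ containing $x$ misses the neck, and the inward normal segment from $x$ hits $\partial W$ at a distance $h(x)<\delta$. Its endpoint is then in $T$. These endpoints form a set $P'\subset T\setminus N$, which is a graph over $P$. Let $\mu=-K\,dA$. The estimate on the derivatives of $h$ gives
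\[
|\mu(P')-\mu(P)|+\big||P'|-|P|\big|\lesssim\int_Ph\lesssim\vol(W).
\]

Put $\iota=1$ if $T$ has a neck and $\iota=0$ otherwise. The points of $S$ whose normal segment has length at least $\delta$ have area $\lesssim\vol(W)$. The neck is covered by $O(\rho^2/r^2)$ intrinsic balls of radius $r$, each of which excludes area $O(r^2)$ from $P$, with absolute constants. So $\mu(S\setminus P)\le C\vol(W)+C_2\rho^2\iota$ with $C_2$ absolute. By Gauss--Bonnet,
\[
c_0\iota\le\mu(T\setminus P')\le2\pi(\chi(S)-\chi(T))+C\vol(W)+C_2\rho^2\iota .
\]
We take $\rho$ so small that $C_2\rho^2\le c_0/2$. As $K\le-1/2$, it follows that $\iota+|T\setminus P'|\lesssim n(W)$. This gives the bound on $|T|-|S|$.

Only $\lesssim\iota$ cells meet the neck. Any other cell that is not a slab either has volume at least $c$, or lies between two sheets of $T$ and within $\delta$ of both. In the latter case it contains area at least $c$ of $T\setminus P'$. Cells have bounded overlap, so the count follows.
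\end{proof}

We now define the cover, using one radius $\tau\in[r,2r]$ for all layers. For a boundary surface $F$ of a layer, let $\U_F$ consist of the neck and of those components of the sets $F\cap\bar B(z,\tau)$, $z\in Z$, that are not contained in the neck. For a layer $W$, form $\U_W$ from $\U_S\cup\U_T$ as follows.
\begin{itemize}
\item If both sheets of a slab at $z$ meet $\bar B(z,\tau)$, identify the two corresponding members, and let them stand for the intersection of the slab with $\bar B(z,\tau)$.
\item Cover each cell that is not a slab by boundedly many closed balls of $W$ of radius $r$, and add these balls.
\end{itemize}
Then $\U_W$ is a sparse cover of $W$. Its intersection graph $G(W)$ has bounded degree and contains the intersection graphs $G(S)$ and $G(T)$ of $\U_S$ and $\U_T$.

Let $d(W)$ be the number of vertices and edges of $G(W)$ that do not belong to both $G(S)$ and $G(T)$. By Lemma \ref{slabs}, only $\lesssim n(W)$ of them are near a cell that is not a slab. Each of the others comes from a set $\bar B(z,\tau)\cap\bar B(z',\tau)$, possibly with $z=z'$, that meets a slab but not both of its sheets. This confines $\tau$ to an interval no longer than the thickness of the slab, which is $\lesssim$ its volume. So the average of $d(W)$ over $\tau$ is $\lesssim n(W)$. We fix $\tau$ such that
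\begin{equation}\label{total}
\sum_W\big(n(W)+d(W)\big)\lesssim V .
\end{equation}

\subsection{Sweeping out a layer}

\begin{lemma}\label{flow}
For a bounded integer $q$, every layer has a filtration by compact regions $X_i\subset X_{i+1}$, $i\in\mathbb Z$, with $X_i=W$ for $i\ge0$ and $\bigcap X_i=S$, such that the following hold for the surfaces $\Sigma_i=\partial X_i\setminus S$.
\begin{enumerate}[label=(\alph*)]
\item $X_{i+1}$ is obtained from $X_i$ either by adding a thin collar, or by adding collars, 0-handles and 1-handles inside disjoint sets of bounded diameter.
\item If $\psi\ge0$ is locally Lipschitz on the closed set between $\Sigma_i$ and $\Sigma_{i+1}$, then
\[
\int_{\Sigma_i}\psi\le\int_{\Sigma_{i+1}}\psi+\int_{X_{i+1}\setminus X_i}|\nabla\psi| .
\]
\item For all $z\in Z$ and $s\in\mathbb Z$ there is $t\in[s,s+q]$ such that $\Sigma_t$ is minimal in $B(z,2r)$.
\end{enumerate}
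\end{lemma}

\begin{proof}
We construct the sequence backwards. Pushing $T$ inwards along its first Jacobi eigenfunction gives a collar foliated by strictly mean convex surfaces. This defines $X_{-1}$. For such a collar, (b) is the divergence theorem.

Suppose now that $X$ has smooth strictly mean convex boundary $\Sigma=\partial X\setminus S$. Let $B$ be a ball around some $z\in Z$, of radius between $2r$ and $3r$, whose boundary is transverse to $\partial X$. Consider the embedded stable minimal surfaces $\Sigma'\subset X\cap B$ with boundary $\Sigma\cap\partial B$. Each is disjoint from $S$ and bounds a region $R\subset X$ together with $\Sigma\cap B$. They exist by \cite{HardtSimon}. They lie in the convex hull of their boundary and have area controlled by its length, so they form a compact family \cite[Section 7]{DR}. Choose one for which $R$ has least volume.

Then $\Sigma'$ is the only such surface in $R$. In particular it minimises area in $R$, so for almost every $y$
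\[
|\Sigma'\cap\{\psi>y\}|\le|\Sigma\cap B\cap\{\psi>y\}|+|R\cap\{\psi=y\}| .
\]
Integrating over $y$ gives (b). Next, compress $\Sigma\cap B$ as much as possible in $R$, discard spheres, and minimise relative to the boundary. The result must again be $\Sigma'$. So $R$ is built from $\Sigma\cap B$ by a collar, 2-handles and 3-handles, which is dual to (a).

Remove $R$ from $X$. The new boundary is weakly mean convex with a convex corner. A short time of mean curvature flow smooths it \cite{EH} and moves it inwards through strictly mean convex surfaces. This is another collar step.

Colour $Z$ with boundedly many colours so that the balls $B(z,5r)$ of each colour are disjoint. Make the replacement in all balls of one colour at once, smooth, and cycle through the colours forever. This gives (c).

At the replacement times of $z$, the surfaces $\Sigma_t$ are stable in $B(z,2r)$ and have area at most $|T|$. So they subconverge smoothly in $B(z,r)$. The boundary of $\bigcap X_i$ is therefore a closed embedded minimal surface, and the definition of a layer forces $\bigcap X_i=S$.
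\end{proof}

Put $Y_i=\overline{W\setminus X_i}\cup T$. By (a), $Y_i$ is obtained from $Y_{i+1}$ by adding collars, 2-handles and 3-handles.

We do not control the number of steps needed to get close to $S$, nor the shape of the $X_i$ at small scales. The next lemma makes this unnecessary.

\begin{lemma}\label{witness}
There is a sparse set of $\lesssim n(W)$ points of $W\setminus S$, called \emph{witnesses}, with the following property. For all $s$, each point of $X_s$ is connected to $S$ or to a witness by a path of bounded diameter in $X_{s+q}$. The same holds, for another set of witnesses, with $Y_s$, $Y_{s-q}$ and $T$ in place of $X_s$, $X_{s+q}$ and $S$.
\end{lemma}

\begin{proof}
For $z\in Z$, consider the components $D$ of the sets $X_t\cap B(z,2r)$ such that $\Sigma_t$ is minimal in $B(z,2r)$, $D$ meets $B(z,r)$, and $D$ misses $S$. For a given $z$, any two are nested or disjoint. Each contains one that is minimal for inclusion, because $\bigcap X_i=S$. Choose a witness in each minimal $D$, and write $t(D)$ for its time. By (c), the witnesses have the required property, and it remains to count them.

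Let $\chi_D$ be a cut-off function equal to $1$ on $B(z,3r/2)$ and compactly supported in $B(z,2r)$, multiplied by $\mathbf 1_D$. It is locally Lipschitz on $X_{t(D)}$. Either $D$ contains $B(z,5r/4)$, or $\Sigma_{t(D)}\cap D$ meets this ball. So the monotonicity formula gives
\[
\int_{\Sigma_{t(D)}}\chi_D+\vol(D)\ge c .
\]
Take finitely many minimal sets $D$ of one colour; they are disjoint. Let $\Psi\ge0$ be Lipschitz on $W$ and at least $1$ on these sets. Apply (b) to $\Psi-\sum_{t(D)>i}\chi_D$ and sum over $-\ell\le i<0$, where $\ell$ is so large that all the $\chi_D$ vanish on $X_{-\ell}$. We obtain
\[
\sum_D\int_{\Sigma_{t(D)}}\chi_D\le\int_T\Psi-\int_{\Sigma_{-\ell}}\Psi+\int_W|\nabla\Psi|+C\sum_D\vol(D).
\]
For $\Psi=1$, Lemma \ref{slabs} gives $|\Sigma_{-\ell}|\ge|S|$ and shows that there are $\lesssim n(W)$ witnesses. Taking for $\Psi$ a cut-off function of a ball of $W$ shows that they are sparse.

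For the $Y_t$, define the sets $D$ in the same way, now missing $T$. Summing (b) for $\chi_D$ over $t(D)\le i<0$ gives $\int_{\Sigma_{t(D)}}\chi_D\lesssim\vol(D)$. Hence $\vol(D)\ge c$, and both bounds follow.
\end{proof}

\subsection{Crossing a layer}
Fix an integer $m\ge2$. Constants $C_m$ may depend on $m$; all other constants do not. We ignore isolated vertices left over by deletions.

\begin{prop}\label{cross}
Each of the following can be done in at most $C_m(n(W)+d(W))$ moves, with degrees at most $C_m$.
\begin{enumerate}[label=(\roman*)]
\item Turning $G(S)$ into $G(W)$ while increasing $b_1(J)$ by at most $b(W)+Cn(W)/m$. Here we assume that no component of $J$ meets two components of $G(S)$.
\item Turning $G(T)$ into $G(W)$ without increasing $b_1(J)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Intermediate graphs.} We begin with (i). The \emph{anchors} are the members of $\U_S$ and the witnesses. Fix a constant $L$ that is large compared with the diameters in Lemma \ref{witness}, and with $q$ times those in Lemma \ref{flow}(a). Two anchors are \emph{linked at time $j$} if a path in $X_j$ of diameter at most $L$ connects them.

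Suppose such a path connects two members of $\U_S$ and stays in slabs, or in a thin collar of $S$. Projecting it to $S$ shows that their distance in $G(S)$ is at most a constant $L'$. Define $K_j$ by adding to $G(S)$ the witnesses in $X_j$, and an edge for every pair linked at time $j$, except for pairs at distance at most $L'$ in $G(S)$.

The graphs $K_j$ increase with $j$, have bounded degree, and equal $G(S)$ for $j$ very negative. Each added edge is near a witness or near a cell that is not a slab. So only $\lesssim n(W)$ vertices and edges are ever added.

For $x\in X_s$, let $a(x)$ be an anchor given by Lemma \ref{witness}. Along a path in $X_s$, the anchors of nearby points are linked at time $s+q$. Since anchors are sparse, we obtain:
\begin{itemize}
\item[$(*)$] if $x$ and $y$ are connected in $X_s$ by a path of diameter $\ell$, then $a(x)$ and $a(y)$ are at distance at most $C(\ell)$ in $K_{s+q}$.
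\end{itemize}
Once $K_q$ has been reached, we can finish using $(*)$ with $X_0=W$. Attach each missing vertex of $G(W)$ to a nearby anchor by one join, which closes no cycle of $J$. Obtain the missing edges by shortcuts, and delete all auxiliary edges.

\smallskip\noindent\textit{One block of steps.}
We now pass from $K_{s+q}$ to $K_{s'+q}$, where $s'=s+mq$. We maintain the following invariant: anchors in the same component of $J$ lie in the same component of $X_{s+q}$.

Let $X^*$ be the union of the components of $X_s$ that meet $X_{s-q}$. By Lemma \ref{flow}(a), there is a homotopy equivalence
\[
\pi:X_{s'+q}\to X^*\cup\Gamma
\]
equal to the identity on $X^*$. Here $\Gamma$ is a finite graph, mapped to $W$ and attached to $X^*$ at finitely many \emph{feet}. The map $\pi$ moves points by at most $C_m$.

Form an auxiliary graph from $K_{s+q}$ and $\Gamma$ by identifying each foot $x$ with $a(x)$. For each witness $p\in X_{s'+q}\setminus X^*$, add a \emph{tether}: an edge from $p$ to $\pi(p)$, or to $a(\pi(p))$ if $\pi(p)\in X^*$.

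A new edge of $K_{s'+q}$ comes from a path in $X_{s'+q}$. Apply $\pi$ to this path, use $(*)$ on its parts in $X^*$, and erase loops. We get a simple path in the auxiliary graph with the same ends and of diameter at most $C_m$. It visits at most $C_m$ anchors, and each vertex lies on at most $C_m$ of these paths.

Let $\Gamma'$ be the part of $\Gamma$ that these paths use, with unnecessary vertices of degree two suppressed. If there are $e$ new edges, then $\Gamma'$ has at most $C_me$ feet and tethered vertices, and all its leaves are among them. So it has at most $C_m(e+b_1(\Gamma'))$ edges. Create the new witnesses, and create $\Gamma'$ and the tethers that were used by joins. Obtain the new edges by shortcuts along the paths, and then delete $\Gamma'$ and the tethers. Apart from the creation of witnesses, this takes at most $C_m(e+b_1(\Gamma'))$ moves. The invariant now holds for $X_{s'+q}$.

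\smallskip\noindent\textit{Counting cycles.}
Write $\beta_i=b_1(X_i)$. By (a), this is non-decreasing, and $b_1(X^*)\ge\beta_{s-q}$. Also $\beta_i\ge b_1(S)$, because $H_1(S)$ injects into $H_1(W)$.

If we identify the feet of $\Gamma'$ that lie in a common component of $X^*$, we get a graph with first Betti number at most $\beta_{s'+q}-\beta_{s-q}$. Identifying those in a common component of $X_{s+q}$ adds at most
\[
\mu_s=\dim\ker\big(H_0(X^*)\to H_0(X_{s+q})\big).
\]
By the invariant, $J$ makes no further identifications. The tether of a new witness closes no cycle. Every other tether belongs to one of the $w_s$ witnesses in $X_{s+q}\setminus X_{s-q}$. So the block increases $b_1(J)$ by at most
\[
(\beta_{s'+q}-\beta_{s+q})+E_s,\qquad\text{where }E_s=(\beta_{s+q}-\beta_{s-q})+\mu_s+w_s .
\]

Each component of $X^*$ contains an anchor, by Lemma \ref{witness}. So the sum of $\mu_s$ over $s\in q\mathbb Z$ is at most the number of times that two components containing anchors merge. This is at most the number of witnesses plus $\max(b_0(S)-1,0)$. Therefore
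\[
\sum_{s\in q\mathbb Z}E_s\lesssim n(W).
\]
The numbers $E_s$ do not depend on $m$. Hence there is a residue class of $q\mathbb Z$ modulo $mq$ on which their sum is $\lesssim n(W)/m$. Use the blocks that start in this class. The total increase of $b_1(J)$ is at most $b(W)+Cn(W)/m$. The same quantity bounds $\sum b_1(\Gamma')$, which gives the bound on the number of moves. This proves (i).

\smallskip\noindent\textit{The other direction.}
For (ii), define the anchors and the graphs $K_j$ from $\U_T$, the sets $Y_j$ and the second set of witnesses. Then $K_0=G(T)$, and $(*)$ holds for $Y_s$ and $K_{s-q}$. We pass from $K_{s-q}$ to $K_{s-2q}$.

Only collars, 2-handles and 3-handles are added. So each witness $p\in Y_{s-2q}$ is connected to a point $x_p\in Y_s$ by a path of bounded diameter in $Y_{s-2q}$. If $p\in Y_{s-q}$, we take this path in $Y_{s-q}$, and then $p$ is already linked to $a(x_p)$. Otherwise create $p$ and join it to $a(x_p)$, which closes no cycle.

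For the same reason, a path in $Y_{s-2q}$ with ends in $Y_s$ can be pushed into $Y_s$ while moving a bounded distance. So by $(*)$ every new edge is obtained by boundedly many shortcuts. Finally, every path in $W$ lies in some $Y_s$ after being pushed slightly off $S$. Once the $K_j$ have stabilised, we can therefore finish as in (i).
\end{proof}

\subsection{Proof of Theorem \ref{count}}
Cross the layers of one handlebody from the inside out, starting from the empty graph. In case (A), then cross the layers of the second handlebody from the outside in. For each layer, build $G(W)$ by Proposition \ref{cross} and mark its new edges. Then delete the edges that are not in the graph of the surface through which we leave. The marking and deleting take $\lesssim d(W)$ moves.

The hypothesis of Proposition \ref{cross}(i) always holds. In the first handlebody, distinct components of $S$ bound disjoint handlebodies, which were built separately. In the second, (i) is used only for product layers, where $S$ is connected and $b(W)=0$.

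In case (B), keep the last graph $G(W)$. We add marked edges between those of its members that meet across the one-sided surface. For this, first connect each member of $\U_{\partial H}$ to its image under the deck involution. As $G(\partial H)$ is connected, this takes one join and $\lesssim g$ other moves. The remaining edges then follow by shortcuts.

The covers $\U_W$, with members identified along common boundary surfaces, form a cover of $M$ by compact connected sets. Each member is a neck or lies in a ball of radius $2r$. The outcome satisfies the hypothesis of Lemma \ref{nerve}. Indeed, if a small connected set lies in the interior of a layer, the members meeting it are pairwise adjacent. If it meets a boundary surface $F$, a member of $\U_F$ that meets it is adjacent to all the others. So the outcome determines $M$.

By \eqref{total}, we have used at most $C_mV$ moves, with degrees at most $C_m$, and
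\[
b_1(J)\le g+CV/m .
\]
By Lemma \ref{code}, there are at most $C_m^V\,V^{g+CV/m}$ possible outcomes. Choose $m$ with $C/m<\eta/2$, and then take $V$ large. \qed

\subsection{Proof of Theorem \ref{main}}
Let $\epsilon_0$ be given by Proposition \ref{lower}, let $\epsilon\le\epsilon_0$, and let $V$ be large. By Theorem \ref{genus}, a non-Haken $M\in\cM$ has Heegaard genus at most $0.1275V$. By Casson and Gordon \cite{CaG}, its splittings of minimal genus are strongly irreducible. So Theorem \ref{count} shows that there are at most $V^{0.128V}$ such manifolds. On the other hand, $\#\cM\ge V^{0.136V}$. The proportion of non-Haken manifolds is therefore at most $V^{-0.008V}=V^{-V/125}$. \qed

\end{document}
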